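# The Prandtl expansion holds as long as the boundary layer is Rayleigh stable, with a global-in-time inviscid limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vanishing viscosity limit for the two-dimensional Navier–Stokes equations with the no-slip condition. For analytic data, Prandtl's expansion was known to hold for a short time. We prove that it holds on every time interval on which the Euler and Prandtl solutions are analytic and the boundary layer profiles have no unstable Rayleigh mode. It also survives for a positive time after such a mode appears. We then find a class of large, $x$-dependent monotone data whose Prandtl solutions stay analytic and concave forever. For these data the expansion and the inviscid limit hold on every finite time interval.

## 1. Introduction

Let $\Omega=\mathbb T\times(0,\infty)$ and $\varepsilon=\sqrt\nu$. Consider

$$\partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu-\nu\Delta u^\nu=f,\qquad \operatorname{div}u^\nu=0,\qquad u^\nu|_{y=0}=0,\tag{1.1}$$

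where $f$ is independent of $\nu$ and may be zero. Let $(u^E,p^E)$ solve the Euler equations with the same force and $u^E_2|_{y=0}=0$. Put $U^e=u^E_1|_{y=0}$. Prandtl's prediction is

$$u^\nu\approx u^E+u^b(t,x,y/\varepsilon)\,e_1,\qquad u^b=U-U^e,$$

where $U(t,x,Y)$ tends to $U^e$ as $Y\to\infty$ and solves

$$U_t+UU_x+vU_Y-U_{YY}=U^e_t+U^eU^e_x,\qquad v=-\int_0^YU_x,\qquad U|_{Y=0}=0.\tag{1.2}$$

### Previous results

For monotone data, (1.2) has a global theory. Xin and Zhang [XZ] constructed weak solutions, and Xin, Zhang and Zhao [XZZ] proved uniqueness and interior regularity. Jia, Lei and Yuan [JLY] obtained global classical solutions for $U^e=1$. A main motivation of [JLY] is the validity of the expansion over long times. On validity, the best results known to me are the following.

* **Analytic data, short time.** This is the theorem of Sammartino and Caflisch [SC]; see also [M, WWZ, NN, KVW]. The time interval comes from a Cauchy–Kovalevskaya argument and is not tied to any event in the boundary layer.
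* **Concave layers, Gevrey data, short time.** This is due to Gérard-Varet, Maekawa and Masmoudi [GMM1, GMM2]; see also [CWZ]. The $x$-dependent case is treated in [GMM2], on an interval $[0,1/K]$ with $K$ large.
* **Symmetric flows, all times.** These include circular and plane-parallel flows; see [GKLMN].

See [CB] for a recent account. In Sobolev classes the expansion is unstable [G], and even concave profiles have rapidly growing viscous modes [GGN].

### New results

Call $(u^E,U)$ an **analytic pair on $[0,T]$** if $u^E$ and $U$ are bounded and Lipschitz in $t$, and there are $\rho,C>0$ such that for all $t\in[0,T]$:

* $\|\partial^\alpha\nabla u^E(t)\|_{L^2}\le C\rho^{-|\alpha|}\alpha!$ for all $\alpha\in\mathbb N^2$;
* $U(t)$ extends holomorphically to $\{|\operatorname{Im}x|<\rho,\ |\arg Y|<\rho\}$, and there $|u^b|+|U_Y|+|U_{YY}|\le Ce^{-\rho|Y|}$.

This is essentially the class of [SC]. No relation between $T$, $\rho$ and $C$ is required.

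Put $\nabla^\perp=(\partial_y,-\partial_x)$, $\Psi=-\int_Y^\infty u^b$, and

$$V=u^E+\varepsilon\nabla^\perp\big[\Psi(t,x,y/\varepsilon)-\Psi(t,x,0)(1+y)e^{-y}\big]+w_0 .$$

Here $w_0=w_0^\varepsilon(x,y)$ is an optional perturbation. It is any real divergence-free field that vanishes at $y=0$, is holomorphic in

$$D_\rho=\{|\operatorname{Im}x|<\rho,\ |\operatorname{Im}y|<\rho\min(1,\operatorname{Re}y)\},$$

and satisfies $\sum_{j\le2}|(\varepsilon\partial_y)^jw_0|\le C\varepsilon e^{-\rho\operatorname{Re}y}$ there.

The field $V$ is divergence free, vanishes at $y=0$, and equals $u^E+u^be_1+O(\varepsilon)$ in $L^2\cap L^\infty$. Let $u^\nu$ be the unique solution of (1.1) with $u^\nu(0)=V(0)$ and $u^\nu-V\in C_tL^2\cap L^2_tH^1_0$. If $u^E(0)$ vanishes on the wall, $U(0)=0$ and $w_0=0$, then $u^\nu(0)=u^E(0)$.

The **Rayleigh growth rate** $\gamma(t,x)$ is the supremum of $\alpha\operatorname{Im}c$ over all $\alpha>0$ and $\operatorname{Im}c>0$ for which

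$$(U-c)(\psi''-\alpha^2\psi)=U''\psi,\qquad U=U(t,x,\cdot),\tag{1.3}$$

has a nonzero solution $\psi\in H^1_0(0,\infty)$. If there is none, $\gamma=0$. Classically $\gamma\le\sup|U_Y|$, and $\gamma=0$ if $U''$ does not change sign (Rayleigh's inflection point theorem).

Fix an analytic pair on $[0,T]$ and $\sigma\in(1/4,1/2)$. The first theorem needs no stability assumption.

**Theorem 1.** *There is $c_*>0$ such that, for small $\nu$, problem (1.1) with a modified force $f+F$ has a solution $V+z$ on $[0,T]$ with $z(0)=0$ and, uniformly in $t$,*

$$\|F\|_{L^2}\le e^{-c_*/\sqrt\nu},\qquad \|z\|_{L^2}+\varepsilon\|\nabla z\|_{L^2}\le C\varepsilon,\qquad\|z\|_{L^\infty}\le C\nu^\sigma .$$

**Theorem 2.** *Let $T_1\le T$. Suppose $\Gamma\in C([0,T_1])$ satisfies $\Gamma(t)>\gamma(t,x)$ for all $t,x$, and $\int_0^{T_1}\Gamma<c_*$. Then for small $\nu$ and $t\le T_1$,*

$$\|u^\nu-u^E-u^be_1\|_{L^2}\le C\nu^{1/2},\qquad\|u^\nu-u^E-u^be_1\|_{L^\infty}\le C\nu^\sigma,\qquad \nu\|\nabla u^\nu\|_{L^2}^2\le C\nu^{1/2}.\tag{1.4}$$

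*In particular:*

1. *If $\gamma\equiv0$, then (1.4) holds on all of $[0,T]$, for every $\sigma<1/2$.*
2. *If $\gamma=0$ for $t<T_R$, where $0\le T_R<T$, then (1.4) holds on $[0,T_R+\delta]$ for some $\delta>0$.*

Statements 1 and 2 follow from the first assertion because $\gamma$ is bounded. Short-time validity is the case $T_R=0$. Neither monotonicity nor concavity is assumed.

The third theorem has hypotheses on the initial data only. Take $u^E=e_1$ and $f=0$. Let $U_0(x,Y)$ increase from $0$ to $1$, with $\omega_0=\partial_YU_0$ smooth and positive on $\mathbb T\times[0,\infty)$ and $\partial_Y\omega_0|_{Y=0}=0$. Assume:

**(G1)** $\omega_0$ is holomorphic in $\{|\operatorname{Im}x|<\rho,\ |\arg Y|<\rho\}$, and $|\omega_0|+|\partial_Y\omega_0|\le Ce^{-\rho|Y|^2}$ there.

**(G2)** The functions $k_0=\partial_Y^2\log\omega_0$ and $p_0=\partial_Y(\partial_xU_0/\omega_0)$ are bounded, and for some $\delta>0$,

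$$k_0+(c-U_0)p_0\le-\delta\qquad\text{for }c=0\text{ and }c=1.$$

**Theorem 3.** *Under (G1) and (G2), equation (1.2) has a global solution with datum $U_0$. It satisfies $U_{YY}\le0$, and $(e_1,U)$ is an analytic pair on every $[0,T]$. Hence (1.4) holds on every finite time interval, for every $\sigma<1/2$.*

**Example.** Let $\vartheta>0$ be any analytic periodic function with $|\vartheta'|<1$, and let

$$U_0=\operatorname{erf}\Big(\frac{Y}{2\sqrt{\vartheta(x)}}\Big).$$

Then $k_0=-1/(2\vartheta)$ and $p_0=-\vartheta'/(2\vartheta)$, so Theorem 3 applies. The thickness of the layer may vary along the wall by an arbitrarily large factor.

To my knowledge, Theorem 3 is the first no-slip inviscid limit for all times for boundary layers that are neither symmetric nor close to symmetric ones. I claim nothing after the Prandtl solution loses analyticity or after the accumulated growth exceeds $c_*$.

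### Method

Theorem 1 gives an error $e^{-c_*/\varepsilon}$. Section 4 shows that errors are amplified by at most $\exp(\varepsilon^{-1}\int\Gamma)$. Viscous instabilities grow like $e^{o(1/\varepsilon)}$, so they never have to be analysed.

Several tools are borrowed. The scalar reduction in Section 2 is a form of Ukai's formula [U]. The norms in Section 3 resemble those of [GMM2], and identity (3.5) adapts the auxiliary unknown of Dietert and Gérard-Varet [DG]. Section 5 uses the good unknown of [AWXY, MW] and the $L^1$ structure of the Crocco equation used in [XZ, XZZ, JLY].

Besides textbook analysis, we use one cited result, due to Romanov [R]; see [CLWZ, Lemmas 8.1 and 8.2].

**Airy lemma.** *The function $A_0(z)=\int_{e^{i\pi/6}z}^\infty\operatorname{Ai}$ has no zeros in $\operatorname{Im}z\le0$, and $\operatorname{Re}(A_0'/A_0)<0$ there.*

Constants never depend on $\varepsilon$.

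## 2. Reduction to a scalar equation

### 2.1 Bounds on $V$

Set

$$L=\partial_t+V\cdot\nabla-\varepsilon^2\Delta,\qquad b=\varepsilon^{-1}U_Y(t,x,y/\varepsilon),\qquad b'=\partial_yV_1-b,\qquad m=1-e^{-y}.$$

By (1.2), $\partial_tu^b$ decays exponentially in a complex sector. After decreasing $\rho$, Cauchy's estimates show that

$$V,\quad V_2/m,\quad \partial_yV_2,\quad b',\quad yb,\quad y^2b/\varepsilon,\quad \varepsilon^2\partial_yb,\quad yLb\tag{2.1}$$

and their $x$-derivatives are bounded on $D_\rho$, uniformly in $t$ and $\varepsilon$.

Write $V=u^E+u^be_1+d$. The residual $\mathfrak r=LV+\nabla p^E-f$ equals

$$\mathfrak r=(Lu^b)e_1+u^b\partial_xu^E+\big(Ld+d\cdot\nabla u^E\big)-\varepsilon^2\Delta u^E .$$

The bracket is $O(\varepsilon e^{-c\operatorname{Re}y})$, because $d$, $\partial_td$, $\partial_xd$, $m\partial_yd$ and $\varepsilon^2\Delta d$ are. In the first two terms insert

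$$V_1=U+O(\varepsilon+|y|),\qquad V_2=\varepsilon v+O(\varepsilon|y|+|y|^2),\qquad \partial_xu^E=U^e_xe_1+O(|y|).$$

The leading part vanishes by (1.2), and the errors are multiplied by exponentially decaying functions of $y/\varepsilon$. Thus on $D_\rho$,

$$|\mathfrak r|\le C\varepsilon e^{-c\operatorname{Re}y}+\varepsilon^2|\Delta u^E|.\tag{2.2}$$

### 2.2 The scalar unknown

Let $\Lambda=|\partial_x|$ and

$$Ig=\int_0^yg,\qquad Ng=\int_0^ye^{-(y-y')\Lambda}g\,dy',\qquad N^*g=\int_y^\infty e^{-(y'-y)\Lambda}g\,dy'.$$

Define $W$ and its $L^2$ adjoint by

$$W\phi=\nabla^\perp N\phi=(\phi-\Lambda N\phi,\,-\partial_xN\phi),\qquad W^*F=F_1-\Lambda N^*F_1+\partial_xN^*F_2 .$$

If $\psi|_{y=0}=0$, then $\|(\partial_y+\Lambda)\psi\|_2=\|\nabla\psi\|_2$. So $W$ is an isometry of $L^2(\Omega)$ onto the divergence-free $L^2$ fields tangent to the wall, and $W^*\nabla^\perp\psi=(\partial_y+\Lambda)\psi$.

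Moreover $W\phi\in H^1_0$ exactly when $\phi\in H_0^1$, and then $\nabla W\phi=W\nabla\phi$. Thus $W$ conjugates the Stokes operator to the Dirichlet Laplacian. It is also bounded on $H^s\cap H^1_0$ for $1\le s\le2$.

Let $\psi=N\phi$ and $w=W\phi$. We have $V\cdot\nabla w-w\cdot\nabla V=\nabla^\perp(V\cdot\nabla\psi)$, and $V\cdot\nabla\psi$ vanishes on the wall. Therefore

$$W^*(V\cdot\nabla w+w\cdot\nabla V)=V\cdot\nabla\phi+(\partial_yV+[\Lambda,V])\cdot\nabla\psi+2W^*(w\cdot\nabla V).$$

Separate the terms containing $b$. We find that $V+w$ solves (1.1) if and only if

$$(L+B+B_0)\phi=-W^*(\mathfrak r+w\cdot\nabla w),\qquad\phi|_{y=0}=0,\tag{2.3}$$

where

$$B=(2\Lambda N^*-1)\,b\,\partial_xN,$$

$$B_0\phi=b'\partial_x\psi+\partial_yV_2\,\partial_y\psi+[\Lambda,V]\cdot\nabla\psi+2W^*(w\cdot\nabla V-w_2be_1).$$

Since $\|[\Lambda,a]\|_{L^2(\mathbb T)\to L^2(\mathbb T)}\le\sum_n|n||\hat a_n|$, the operator $B_0$ is bounded on $L^2$ uniformly in $\varepsilon$.

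Finally, $N=I-I\Lambda N$ gives

$$B=-A+R,\qquad A=b\,\partial_xI,\qquad R=bIN\Lambda\partial_x+2\Lambda N^*bN\partial_x .\tag{2.4}$$

The operator $A$ is the derivative-losing term of the linearized Prandtl equation. The remainder $R$ has size $\varepsilon\Lambda^2$.

## 3. Proof of Theorem 1

### 3.1 Spaces

Let $\beta=4\sigma-1\in(0,1)$, $\varrho=(\varepsilon+m)^{-\beta}$ and $H=L^2(\Omega;\varrho\,dx\,dy)$. The weights $\varrho^{\pm1}$, extended evenly in $y$, are Muckenhoupt $A_2$ weights uniformly in $\varepsilon$. Also $\|g\|_2\lesssim\|g\|_H\lesssim\|g\|_2+\|g\|_\infty$.

The commuting fields $Z=(\partial_x,m\partial_y)$ generate the group

$$G_\theta g=g(x+\theta_1,y_\theta),\qquad e^{y_\theta}-1=e^{\theta_2}(e^y-1).$$

We have $G_\theta\partial_y=a_\theta\partial_yG_\theta$, where $a_\theta=1/\partial_yy_\theta=1+(e^{-\theta_2}-1)e^{-y}$. Fix $r_0$ so small that for complex $|\theta_i|\le r_0$ we have $(x+\theta_1,y_\theta)\in D_{\rho/2}$ and $|\partial_yy_\theta-1|\le1/2$.

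Call an operator $P$ **regular** if $G_\theta PG_{-\theta}$ extends holomorphically to this polydisc as a bounded operator on $H$, uniformly in $\theta,t,\varepsilon$. Products of regular operators are regular.

**Lemma 3.1.** *The following are regular: bounded Fourier multipliers in $x$; multiplication by the functions (2.1) and their $x$-derivatives; and*

$$W,\quad W^*,\quad y^{-1}I,\quad y^{-2}Iy,\quad(e^y-1)^{-1}I,\quad B_0,\quad\varepsilon^{-1}R(1+\Lambda)^{-2}.$$

*Proof.* The first two classes are clear. Conjugation replaces a kernel $\mathcal K(y,y')$ by $\mathcal K(y_\theta,y'_\theta)\,\partial_{y'}y'_\theta$. We have $|y_\theta|\simeq y$, and $\operatorname{Re}(y_\theta-y'_\theta)\ge(y-y')/2$ for $y>y'$.

Hence, on each Fourier mode, the conjugates of $\Lambda N$, $\Lambda N^*$, $y^{-1}N$, $y^{-1}I$, $y^{-2}Iy$ and $(e^y-1)^{-1}I$ are dominated by the Hardy–Littlewood maximal function in $y$. The conjugate of $N^*y^{-1}$ is dominated by the adjoint of $y^{-1}I$. Muckenhoupt's theorem shows that all of these are regular. So are $W$, $W^*$ and, by the commutator bound above, $B_0$.

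For $R$, write

$$bIN=(y^2b)(y^{-2}Iy)(y^{-1}N),\qquad N^*bN=(N^*y^{-1})(y^2b)(y^{-1}N),$$

and use $y^2b=O(\varepsilon)$. The outer $\Lambda$ in (2.4) is a bounded multiplier times $\partial_x$, which passes through $b$ by the Leibniz rule. ∎

Let $0<r\le r_0/2$, $\lambda_0\ge K\ge1$ and $\lambda_j=\lambda_0+Kj$. With $g_\alpha=Z^\alpha g/\alpha!$ and $0\le s\le5$, set

$$[g]_s=\sum_{\alpha\in\mathbb N^2}\lambda_{|\alpha|}^s\,r^{|\alpha|}\,\big\|e^{-\lambda_{|\alpha|}t}g_\alpha\big\|_{L^2(0,T;H)} .$$

Define $[g]_{s,\infty}$ and $[g]_{s,\sup}$ in the same way, using $L^\infty(0,T;H)$ and $L^\infty_{t,x,y}$. The radius of analyticity is $re^{-Kt}$, which never vanishes.

For regular $P$ we have $(Pg)_\alpha=\sum_{\alpha'\le\alpha}P_{\alpha'}g_{\alpha-\alpha'}$ with $\|P_{\alpha'}\|\le Cr_0^{-|\alpha'|}$. Also $\lambda_{j+l}\le(1+l)\lambda_j$ and $Z_ig_\alpha=(\alpha_i+1)g_{\alpha+e_i}$. Consequently

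$$[Pg]_s\le C[g]_s,\qquad \lambda_0[g]_s\le[g]_{s+1},\qquad [Z_ig]_s\le r^{-1}e^{KT}[g]_{s+1},\tag{3.1}$$

with $C$ independent of $K,r,\lambda_0$. The same holds for $[\cdot]_{s,\infty}$. Since $a_\theta^{\pm1}$ are bounded, the sums formed with $(\nabla g)_\alpha$ and with $\nabla(g_\alpha)$ are comparable.

### 3.2 Drift and diffusion

**Lemma 3.2.** *One can fix $K$ and $r$ so that the following holds for all $\lambda_0\ge K$, with $C$ independent of $\lambda_0$. If $\phi(0)=0$ and $\phi$ satisfies the homogeneous Dirichlet or Neumann condition, then*

$$[\phi]_{s+1}\le C[L\phi]_s\qquad(s=3,4).\tag{3.2}$$

*In the Dirichlet case,*

$$[\phi]_{3,\infty}+[\varepsilon\nabla\phi]_{3,\infty}\le C[(\partial_t-\varepsilon^2\Delta)\phi]_3 .\tag{3.3}$$

*Proof.* Fix $\varepsilon$ and suppose the right side is finite. For real $\theta$, the function $G_\theta\phi$ solves a uniformly parabolic problem whose coefficients and data are smooth in $\theta$. Hence each $\phi_\alpha$ lies in $L^2_tH^2\cap H^1_tL^2$ and satisfies the same initial and boundary conditions.

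We have $|V\cdot\nabla\varrho|+\varepsilon|\nabla\varrho|\le C\varrho$. Suppose $(L+\lambda)\varphi=g+\varepsilon\partial_yh$, with $h|_{y=0}=0$ in the Neumann case. For large $\lambda$, testing with $\varrho\varphi$ gives, in $L^2_tH$,

$$\lambda\|\varphi\|+\lambda^{1/2}\|\varepsilon\nabla\varphi\|\le C\big(\|g\|+\lambda^{1/2}\|h\|\big).\tag{3.4}$$

Write $V\cdot\nabla=\mathbf v\cdot Z$ with $\mathbf v=(V_1,V_2/m)$. Expanding $G_\theta L\phi$ in $\theta$ gives

$$L\phi_\alpha=(L\phi)_\alpha-\sum_{0<\alpha'\le\alpha}\big(\mathbf v_{\alpha'}\cdot Z+\varepsilon\partial_y\,c_{\alpha'}\varepsilon\partial_y+\tilde c_{\alpha'}\varepsilon\partial_y\big)\phi_{\alpha-\alpha'},$$

where the coefficients are bounded by $Cr_0^{-|\alpha'|}$.

Apply (3.4) to $e^{-\lambda t}\phi_\alpha$ with $\lambda=\lambda_{|\alpha|}$, multiply by $\lambda^sr^{|\alpha|}$, and sum over $|\alpha|\le n$. Call the resulting left side $Q_n$.

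The drift terms involve $\phi_{\alpha''}$ with $\alpha''=\alpha-\alpha'+e_i$, so $|\alpha''|\le|\alpha|$. They carry a factor $|\alpha''|\le\lambda_{|\alpha''|}/K$ and a factor $r^{|\alpha'|-1}r_0^{-|\alpha'|}$. They therefore contribute at most $CK^{-1}Q_n$. The other two terms contribute at most $CrQ_n$. Hence

$$Q_n\le C[L\phi]_s+C(K^{-1}+r)Q_n ,$$

with $C$ independent of $K,r,\lambda_0$. Taking $K$ large and $r$ small proves (3.2).

For (3.3), let $(\partial_t+\lambda-\varepsilon^2\Delta)\varphi=g$ with Dirichlet condition. Test first with $\varrho\varphi$. Then test the equation for $\varrho^{1/2}\varphi$ with $-\varepsilon^2\Delta(\varrho^{1/2}\varphi)$. This gives

$$\|(\varphi,\varepsilon\nabla\varphi)\|_{L^\infty H}+\|(\varepsilon\nabla\varphi,\varepsilon^2\nabla^2\varphi)\|_{L^2H}\le C\|g\|_{L^2H}.$$

Sum as before. There is no drift term, and the other commutators are absorbed for small $r$. ∎

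### 3.3 Inverting the linearized operator

Let $\Pi$ be the projection onto $\Lambda\le\kappa/\varepsilon$, and put $\mathcal L_\kappa=L-A+B_0+R\Pi$. Let $X$ be the space of $\phi$ vanishing at $t=0$ and at $y=0$, with norm

$$\|\phi\|_X=[\phi]_4+[\phi]_{3,\infty}+[\varepsilon\nabla\phi]_{3,\infty}.$$

**Lemma 3.3.** *One can fix $\lambda_0$ and $\kappa>0$ so that, for small $\varepsilon$, the operator $\mathcal L_\kappa$ has a linear right inverse $S$ with $\|Sg\|_X\le C[g]_3$.*

*Proof.* Given $g$, solve $L\varphi=g$ with Dirichlet condition. Then solve $L\xi=\varphi$ with *Neumann* condition. Both have zero initial data. Put

$$\phi=S_0g=\varphi+A\xi .$$

This vanishes at $t=0$ and at $y=0$. Since $A=(yb)(y^{-1}I)\partial_x$, (3.1) and (3.2) give $[\xi]_5+[\phi]_4\le C[g]_3$. Here and below $C$ is independent of $\lambda_0$ and $\kappa$. By construction,

$$(L-A)\phi=g+E\xi,\qquad E=LA-AL-A^2 .$$

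The leading second-order terms in $E$ cancel. To see this, let $h=\partial_xI\xi$. The Neumann condition gives $L(I\xi)|_{y=0}=0$. Computing $\partial_yL(I\xi)$ and integrating, we get

$$L(I\xi)=I\big(L\xi+\partial_yV_1\,h+\partial_yV_2\,\xi\big).$$

Also

$$Lh=\partial_xL(I\xi)-\partial_xV_1\,h-\partial_xV_2\,\xi,\qquad L(bh)=bLh+(Lb)h-2\varepsilon^2\nabla b\cdot\nabla h .$$

Since $A\xi=bh$ and $\partial_yV_1=b+b'$, it follows that

$$\begin{aligned}E\xi={}&A(\partial_yV_2\,\xi)+(Lb-b\,\partial_xV_1)h-b\,\partial_xV_2\,\xi-2\varepsilon^2\partial_yb\,\partial_x\xi\\&+A(b'h)-2\varepsilon^2\partial_xb\,\partial_xh .\end{aligned}\tag{3.5}$$

By (2.1) and Lemma 3.1, the first line consists of regular operators applied to $\xi$ and $\partial_x\xi$. The second line is $\varepsilon$ times regular operators applied to $\partial_x\xi$ and $\partial_x^2\xi$, because $A(b'h)=(y^2b)(y^{-2}Iy)\partial_x(b'y^{-1}h)$. Hence

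$$[E\xi]_3\le C[\xi]_4+C\varepsilon[\xi]_5\le C(\lambda_0^{-1}+\varepsilon)[g]_3 .$$

Furthermore $[B_0\phi]_3\le C\lambda_0^{-1}[\phi]_4$, and

$$[R\Pi\phi]_3\le C\varepsilon[(1+\Lambda)^2\Pi\phi]_3\le C(\varepsilon+\kappa)[\phi]_4 .$$

So $\mathcal L_\kappa S_0-1$ has norm at most $1/2$ for $[\cdot]_3$, once $\lambda_0$ is large and $\kappa,\varepsilon$ are small. Set $S=S_0(\mathcal L_\kappa S_0)^{-1}$. Then $[Sg]_4\le C[g]_3$. The equation now gives $[(\partial_t-\varepsilon^2\Delta)Sg]_3\le C[g]_3$, and (3.3) completes the proof. ∎

### 3.4 The nonlinear problem

All parameters are now fixed. Use the one-dimensional Sobolev inequalities in $x$ and $y$, together with $1\le\varepsilon^{\beta-1}(\varepsilon+m)\varrho$. They give

$$\|g\|_\infty^2\le C\varepsilon^{\beta-1}\sum_{i,j\le1}\|\partial_x^ig\|_H\,\|(\varepsilon\partial_y+Z_2)\partial_x^jg\|_H .$$

Therefore $w=W\phi$ satisfies

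$$[w]_{1,\sup}\le C\varepsilon^{(\beta-1)/2}\|\phi\|_X .\tag{3.6}$$

Write $w\cdot\nabla=\mathbf w\cdot Z$, where $\mathbf w=(w_1,w_2/m)$ and

$$w_2/m=w_2-(e^y-1)^{-1}I\partial_xw_1 .$$

The conjugates of $(e^y-1)^{-1}I$ are bounded on $L^\infty$ as well as on $H$. So $[\mathbf w]_3\le C[w]_4$ and $[\mathbf w]_{0,\sup}\le C[w]_{1,\sup}$.

The Leibniz rule gives $[g\tilde g]_3\le C([g]_3[\tilde g]_{0,\sup}+[g]_{0,\sup}[\tilde g]_3)$. Hence

$$[W\phi\cdot\nabla W\tilde\phi]_3\le C\varepsilon^{(\beta-1)/2}\|\phi\|_X\|\tilde\phi\|_X .$$

By (2.2) and Cauchy's estimates, $[\mathfrak r]_3\le C\varepsilon$. So for small $\varepsilon$ the map

$$\phi\mapsto-SW^*(\mathfrak r+W\phi\cdot\nabla W\phi)$$

is a contraction on a ball of radius $C\varepsilon$ in $X$. Let $\phi$ be its fixed point and $z=W\phi$. The bounds on $z$ follow from the definition of $X$ and from (3.6), since $\varepsilon^{(1+\beta)/2}=\nu^\sigma$.

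By (2.3) and (2.4), $V+z$ solves (1.1) with the additional force $F=WR(1-\Pi)\phi$. Put $r_T=re^{-KT}$. Then $\|\partial_x^j\phi(t)\|_H\le C\varepsilon\,j!\,r_T^{-j}$, so $\|e^{r_T\Lambda/2}\phi(t)\|_H\le C\varepsilon$. Therefore, for small $\varepsilon$,

$$\|F(t)\|_2\le C\varepsilon\|(1+\Lambda)^2(1-\Pi)\phi(t)\|_H\le e^{-c_*/\varepsilon},\qquad c_*=\kappa r_T/4 .$$

This proves Theorem 1. ∎

## 4. Proof of Theorem 2

In this section norms are unweighted. Note that $\min\Gamma>0$.

### 4.1 Frozen profiles

For $\alpha\in\mathbb R$, let $N_\alpha$ and $N_\alpha^*$ be the operators $N$ and $N^*$ on $L^2(0,\infty)$ with $\Lambda$ replaced by $|\alpha|$. Put $\Delta_\alpha=\partial_Y^2-\alpha^2$.

**Lemma 4.1.** *There are $C,\varepsilon_0>0$ with the following property. Let $\varepsilon<\varepsilon_0$, $t\le T_1$, $x\in\mathbb T$, $U=U(t,x,\cdot)$, $\alpha\in\mathbb R$ and $\operatorname{Re}\lambda\ge\Gamma(t)$. If $\phi\in H^2\cap H^1_0$ and*

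$$(\lambda+i\alpha U-\varepsilon\Delta_\alpha)\phi+(2|\alpha|N_\alpha^*-1)(i\alpha U'N_\alpha\phi)=g,\tag{4.1}$$

*then $\|\phi\|_2\le C\|g\|_2$.*

*Proof.* Otherwise there is a sequence with $\varepsilon_n\to0$, $\|\phi_n\|=1$ and $\|g_n\|\to0$. We pass to subsequences freely and often drop the index. By complex conjugation we may take $\alpha\ge0$. We may assume that $(t_n,x_n)$ converges. The profiles then converge in $C^1$, and their second derivatives converge weak-$*$.

Let $\psi=N_\alpha\phi$. Then $\psi(0)=\psi'(0)=0$ and $\|\psi'\|^2+\alpha^2\|\psi\|^2=1$. Testing (4.1) with $\phi$ gives

$$\operatorname{Re}\lambda+\varepsilon\|\phi'\|^2+\varepsilon\alpha^2\le\|g\|+3\|\alpha U'\psi\|\le C .\tag{4.2}$$

In particular $\|\alpha U'\psi\|\ge c>0$. Since $|\psi|\le Y^{1/2}$, the numbers $\alpha_n$ stay away from $0$. Applying $\partial_Y-\alpha$ to (4.1) gives the Orr–Sommerfeld equation

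$$(\lambda+i\alpha U-\varepsilon\Delta_\alpha)\Delta_\alpha\psi-i\alpha U''\psi=(\partial_Y-\alpha)g .\tag{4.3}$$

*Case 1: $\alpha_n\to\alpha\in(0,\infty)$.* Then $\psi_n$ converges weakly in $H^1_0$ and locally uniformly. The limit $\psi$ is nonzero, because $U'$ decays and $\|\alpha U'\psi_n\|\ge c$.

If $|\lambda_n|\to\infty$, dividing (4.3) by $\lambda_n$ gives $\Delta_\alpha\psi=0$, so $\psi=0$. Otherwise $\lambda_n\to\lambda$, and $\psi$ solves (1.3) with $c=i\lambda/\alpha$. Then $\gamma(t,x)\ge\operatorname{Re}\lambda\ge\Gamma(t)$. Both conclusions are contradictions.

*Case 2: $\alpha_n\to\infty$.* Put $\mu_n=\varepsilon\alpha^2$. By (4.2) we may assume $\mu_n\to\mu\in[0,\infty)$. Let $\tilde\psi(s)=\alpha^{1/2}\psi(s/\alpha)$ and $\tilde g(s)=\alpha^{-1/2}g(s/\alpha)$. Then

$$\big(\lambda+i\alpha U(s/\alpha)-\mu_n\Delta_1\big)\Delta_1\tilde\psi=i\alpha^{-1}U''\tilde\psi+(\partial_s-1)\tilde g .$$

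We have $\|\tilde\psi\|\ge c$. The function

$$e_n=|\tilde\psi|^2+|\tilde\psi'|^2+\mu_n|\tilde\psi''|^2+\frac{|\tilde g|^2}{\|g_n\|+1/n}$$

has bounded integral. Integrating both sides below in $s_n$ shows that there is $s_n>0$ with

$$|\tilde\psi(s_n)|^2\ge c\int_0^\infty e_n(s)\langle s-s_n\rangle^{-2}ds .$$

Set $s_n'=0$ if $s_n$ is bounded, and $s'_n=s_n$ if $s_n\to\infty$. The functions $\tilde\psi(s_n'+\cdot)/\tilde\psi(s_n)$ converge locally uniformly to some $\Theta\not\equiv0$. The limit is defined on $(0,\infty)$ or on $\mathbb R$ respectively, and

$$\int(|\Theta|^2+\mu|\Theta''|^2)\langle s\rangle^{-2}ds<\infty .\tag{4.4}$$

On the half-line $\Theta(0)=0$, and also $\Theta'(0)=0$ if $\mu>0$. The normalized right sides tend to zero as distributions.

It suffices to show that $\omega=\Theta''-\Theta$ vanishes, since (4.4) and the boundary condition then force $\Theta=0$.

Let $\lambda_n'=\lambda+i\alpha U(s_n'/\alpha)$. The functions $\alpha U((s'_n+s)/\alpha)-\alpha U(s'_n/\alpha)$ converge in $C^1_{\rm loc}$ to $b_*s$ for some real $b_*$. If $|\lambda'_n|\to\infty$, then $\omega=0$ as in Case 1. Otherwise

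$$\mu\omega''=(\lambda'+\mu+ib_*s)\omega,\qquad\operatorname{Re}\lambda'>0 .$$

If $\mu=0$, this gives $\omega=0$. If $\mu>0$, then $(|\omega|^2)''\ge2|\omega|^2$. By (4.4), the convex function $|\omega|^2$ cannot grow linearly. On $\mathbb R$ it is therefore constant, hence zero.

On the half-line, the same argument shows that $|\omega|$ is nonincreasing, and that the bounded solutions form a space of dimension at most one. The conditions $\Theta(0)=\Theta'(0)=0$ give

$$\int_0^\infty e^{-s}\omega\,ds=0 .\tag{4.5}$$

If $b_*=0$, then $\omega$ is a multiple of a decaying exponential, and (4.5) gives $\omega=0$.

If $b_*\neq0$, we may assume $b_*>0$ by conjugation. Then $\omega$ is a multiple of $\mathcal A'$, where

$$\mathcal A(s)=A_0(z+\varsigma s),\qquad\varsigma=(b_*/\mu)^{1/3},\qquad z=-i\,\frac{\lambda'+\mu}{\mu\varsigma^2}.$$

Since $\operatorname{Im}z<0$, the Airy lemma shows that $|\mathcal A|$ is strictly decreasing. Hence

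$$\int_0^\infty e^{-s}\mathcal A'\,ds=-\mathcal A(0)+\int_0^\infty e^{-s}\mathcal A\,ds\ne0,$$

and (4.5) again gives $\omega=0$. ∎

### 4.2 Variable profiles

Use the variables $(\tau,X,Y)=(t,x,y)/\varepsilon$, and let $\nabla,\Lambda,N$ refer to them. Multiply the operator in (2.3) by $\varepsilon$ and add $\Gamma$. The result is

$$\mathcal M=\partial_\tau+\Gamma(\varepsilon\tau)+V\cdot\nabla-\varepsilon\Delta+\mathcal B+\varepsilon B_0,\qquad\mathcal B=(2\Lambda N^*-1)U_Y\partial_XN .$$

On an interval $[0,\tau_1]$ with $\tau_1\le T_1/\varepsilon$, let $\|\cdot\|$ be the space-time $L^2$ norm, and put

$$\mathcal N(\Phi)=\|\Phi\|_{L^\infty L^2}+\|\Phi\|+\varepsilon^{1/2}\|\nabla\Phi\| .$$

**Lemma 4.2.** *Let $\varepsilon$ be small. If $\mathcal M\Phi=g+\varepsilon^{1/2}\operatorname{div}h$ with zero initial and Dirichlet data, then $\mathcal N(\Phi)\le C(\|g\|+\|h\|)$, with $C$ independent of $\tau_1$.*

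*Proof.* Without $\mathcal B$, this is the energy estimate. Subtracting the solution of that problem, and using that $\mathcal B$ is bounded, we reduce to $h=0$.

Let $\ell=\varepsilon^{-1/4}$, and let $J$ be multiplication by the indicator of $\{Y<\ell^{1/2}\}$. The operator $N$ only uses smaller values of $Y$, the operator $N^*$ only uses larger ones, and $U_Y$ decays. Hence, in operator norm,

$$\mathcal B=P\,U_Y\,Q+o(1),\qquad P=J(2\Lambda N^*-1)J,\qquad Q=J\partial_XNJ .$$

The energy estimate therefore gives

$$\mathcal N(\Phi)\le C\|g\|+C\|J\Phi\| .\tag{4.6}$$

Take $\chi_1\in C_c^\infty(-1,1)$ with $\int\chi_1^2=1$. Take a cutoff $\chi_2$ equal to $1$ on $[0,1]$ and supported in $[0,2]$. Set

$$\chi=\ell^{-1}\chi_1\Big(\frac{\tau-\tau_0}{\ell}\Big)\chi_1\Big(\frac{X-X_0}{\ell}\Big)\chi_2\Big(\frac Y\ell\Big).$$

For quantities depending on $(\tau_0,X_0)$, write $\|\cdot\|_{\rm av}^2=\iint\|\cdot\|^2d\tau_0\,dX_0$. Then $\|J\Phi\|\le\|\chi\Phi\|_{\rm av}\le\|\Phi\|$.

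Let $t_0$ be the point of $[0,T_1]$ nearest to $\varepsilon\tau_0$, and let $U^0=U(t_0,\varepsilon X_0,\cdot)$. Define

$$\mathcal M^0=\partial_\tau+\Gamma(t_0)+U^0\partial_X-\varepsilon\Delta+\mathcal B^0,$$

where $\mathcal B^0$ is $\mathcal B$ with $U^0$ in place of $U$.

Problem (4.1) is solvable for large $\lambda$. By Lemma 4.1 and continuation, it is solvable throughout $\operatorname{Re}\lambda\ge\Gamma(t_0)$, with a bounded holomorphic resolvent. The Paley–Wiener and Plancherel theorems give

$$\|\chi\Phi\|\le C\|\mathcal M^0(\chi\Phi)\| .$$

We claim that $\|\mathcal M^0(\chi\Phi)-\chi g\|_{\rm av}=o(1)\mathcal N(\Phi)$. Together with (4.6), this proves the lemma. There are four kinds of terms.

* Terms in which a derivative falls on $\chi$ are $O(\ell^{-1})\mathcal N(\Phi)$.
* On the support of $\chi$ we have $|V-U^0e_1|\le C\varepsilon\ell$. So the drift error is at most $C\varepsilon\ell\|\nabla\Phi\|\le C\varepsilon^{1/4}\mathcal N(\Phi)$.
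* The terms with $\Gamma-\Gamma(t_0)$ and $\varepsilon B_0$ are $o(1)\|\Phi\|$.
* Up to an error $o(1)\|\Phi\|$, the term $(\mathcal B^0\chi-\chi\mathcal B)\Phi$ equals
$$PU^0_Y[Q,\chi]\Phi+P(U_Y^0-U_Y)\chi Q\Phi+[P,\chi]U_YQ\Phi .$$

In the last expression the middle term is small, because $U_Y$ is uniformly continuous. For the commutators, note that $\chi_2(Y/\ell)=1$ on the range of $J$. The operators $P$ and $Q$ are Fourier multipliers in $X$ with operator-valued symbols. These symbols have Lipschitz constant $O(\ell^{1/2})$, since $|\partial_\alpha(\alpha e^{-|\alpha|s})|\le1$ and $Y$ ranges over an interval of length $\ell^{1/2}$.

For a multiplier with symbol $\mathfrak m$ and a function $\eta(X)$, Plancherel's theorem in $X$ and $X_0$ gives

$$\int\|[\mathfrak m(D_X),\eta(\cdot-X_0)]\varphi\|_2^2\,dX_0\le\operatorname{Lip}(\mathfrak m)^2\,\|\eta'\|_2^2\,\|\varphi\|_2^2 .$$

So both commutator terms are $O(\ell^{-1/2})\|\Phi\|$. This proves the claim. ∎

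### 4.3 Conclusion

Write $u^\nu=V+z+w$, with $z$ from Theorem 1 and $w=W\phi$. Put

$$\mathcal E(t)=\exp\Big(-\varepsilon^{-1}\int_0^t\Gamma\Big),\qquad\Phi=\mathcal E\phi,\qquad \Gamma_1=\int_0^{T_1}\Gamma<c_* .$$

Since $\nabla W=W\nabla$ on $H^1_0$, we have $W^*\operatorname{div}=\operatorname{div}W^*$ in $H^{-1}$. So in the inner variables,

$$\mathcal M\Phi=-\mathcal E\operatorname{div}W^*(z\otimes w+w\otimes z+w\otimes w)-\varepsilon\mathcal EW^*F .$$

Apply Lemma 4.2, the bound $\|z\|_\infty\le C\varepsilon^{(1+\beta)/2}$, and Ladyzhenskaya's inequality. They give

$$\mathcal N(\Phi)\le C\varepsilon^{-1/2}e^{-c_*/\varepsilon}+C\varepsilon^{\beta/2}\mathcal N(\Phi)+C\varepsilon^{-1}e^{\Gamma_1/\varepsilon}\mathcal N(\Phi)^2 .$$

Since $\Gamma_1<c_*$, continuity in $\tau_1$ yields $\mathcal N(\Phi)\le C\varepsilon^{-1/2}e^{-c_*/\varepsilon}$. In the original variables, $\sup_{t\le T_1}\|\phi\|_2\le e^{-c/\varepsilon}$ for some $c>0$.

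It remains to improve the norm. With $\tilde u=V+z$,

$$(\partial_t-\varepsilon^2\Delta)\phi=-W^*(\tilde u\cdot\nabla w+w\cdot\nabla\tilde u+w\cdot\nabla w+F),$$

and $\|\tilde u\|_\infty+\varepsilon^{1/2}\|\nabla\tilde u\|_2\le C$. By standard semilinear theory, $\phi$ is continuous in $H^{5/4}$ as long as $M(t)=\sup_{[0,t]}\|\phi\|_{H^{5/4}}$ stays finite. Interpolation gives

$$\|w\|_\infty+\|\nabla w\|_2\le C\|\phi\|_{H^{9/8}}\le C\|\phi\|_2^{1/10}M^{9/10}.$$

The Dirichlet heat semigroup maps $L^2$ to $H^{5/4}$ with norm at most $C(\varepsilon^2t)^{-5/8}$. Duhamel's formula gives $M\le e^{-c'/\varepsilon}(1+M^2)$, and so $M\le2e^{-c'/\varepsilon}$ by continuity.

Thus $w$ is exponentially small in $H^1\cap L^\infty$. Now (1.4) follows from the bounds on $V$ and $z$. ∎

## 5. Proof of Theorem 3

The notation of this section is independent of Sections 2–4. Let $\omega=U_Y$, and let $M$ bound $|k_0|$ and $|p_0|$. Fix $T$ and work on $[0,T+1]$. Constants may depend on $T$ and $U_0$. Set

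$$c_1=\tfrac\delta2e^{-6M(T+1)},\qquad\varpi=e^{\mu(t)Y^2},\qquad\mu=\frac1{100(t+\tau)},$$

where $\tau$ is so large that $\mu\le\min(c_1,\rho)/4$.

Expanding $\|\partial_Y(\varpi g)-2\mu Y\varpi g\|_2^2$ gives the weighted Poincaré inequality

$$\|\langle Y\rangle\varpi g\|_{L^2_Y}\le C\|\varpi g_Y\|_{L^2_Y}.\tag{5.1}$$

Since $\mu'=-100\mu^2$, integration by parts gives, for complex $\zeta$ with $|\zeta-1|\le1/10$ and Dirichlet or Neumann condition,

$$\operatorname{Re}\int\varpi^2(g_t-\zeta g_{YY})\bar g\,dY\ge\frac12\frac d{dt}\|\varpi g\|_2^2+\frac12\|\varpi g_Y\|_2^2 .\tag{5.2}$$

### 5.1 Local theory

Consider

$$\omega_t-\zeta\omega_{YY}=-U\omega_x-v\omega_Y,\qquad\omega_Y|_{Y=0}=0,\qquad U=1-\int_Y^\infty\omega,\qquad v=-\int_0^YU_x .\tag{5.3}$$

With $\hat\omega_n$ the Fourier coefficients in $x$, let $\|\omega\|_\rho=\sum_ne^{\rho|n|}\|\varpi\partial_Y\hat\omega_n\|_2$.

**Lemma 5.1.** *Let $\rho_1>0$ and $\|\omega(t_0)\|_{\rho_1}\le A$, with $A\ge1$. Then (5.3) has a solution for a time $c/A^2$, continuous and bounded in $\|\cdot\|_{\rho_1/4}$. It depends holomorphically on $\zeta$ and on the datum. The constant $c$ depends only on $\rho_1,\tau,T$.*

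*Proof.* Put $g_n=e^{(\rho_1/2-K(t-t_0))(1+|n|)}\hat\omega_n$ for $t-t_0\le\rho_1/(4K)$. Let $h_n$ be the right side of (5.3), weighted in the same way. Set

$$\mathsf a=\sum_n\|\varpi\partial_Yg_n\|_{L^\infty L^2},\qquad \mathsf b=\sum_n(1+|n|)\|\varpi g_n\|_{L^2L^2}.$$

Apply (5.2) to $g_n$ and to $\partial_Yg_n$, and use (5.1). This gives

$$\mathsf a+K^{1/2}\mathsf b\le CA+C\sum_n\|\varpi h_n\|_{L^2L^2}.$$

Estimating $U$ and $v$ in $L^\infty_Y$ bounds the last sum by $C(1+\mathsf a)\mathsf b$. The analogous bound holds for differences. So the Picard iteration converges in the norm $\mathsf a+K^{1/2}\mathsf b$ when $K$ is a large multiple of $A^2$. ∎

Take $\zeta=1$ and the datum $\omega_0$. Integrating (5.3) from $Y=\infty$ gives the equation in (1.2). The trace $U|_{Y=0}$ solves Burgers' equation with zero datum, so it vanishes. The solution is smooth for $t>0$ by parabolic regularity. Comparison with $ce^{-Ct-MY^2/2}$ shows that $\omega>0$.

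Such solutions are unique, by Lemma 5.2 below. Let $[0,T_*)$, with $T_*\le T+1$, be the maximal interval on whose compact subsets $\omega$ is continuous in some norm $\|\cdot\|_{\rho_1}$.

### 5.2 Concavity is preserved

Define the Crocco unknown by $q(t,x,U)=\omega$. As in [JLY], it solves

$$q_t+\eta q_x=q^2q_{\eta\eta}\quad(0<\eta<1),\qquad q_\eta|_{\eta=0}=0,\tag{5.4}$$

and $q\to0$ uniformly as $\eta\to1$. Put

$$a=\omega_Y/\omega,\qquad k=a_Y=qq_{\eta\eta},\qquad p=\partial_Y(U_x/\omega)=q_x/q .$$

For $c\in\{0,1\}$ put

$$f_c=(q_t+cq_x)/q=k+(c-\eta)p .$$

The key identity is

$$k=(1-\eta)f_0+\eta f_1 .\tag{5.5}$$

It expresses $k$ through derivatives along two translations that preserve (5.4).

**Lemma 5.2.** *Let $q_1$ be a subsolution and $q_2$ a supersolution of (5.4). Suppose both are positive, continuous, smooth for $t>0$, and satisfy the Neumann condition. Suppose $q_1\to0$ uniformly as $\eta\to1$. If $q_1\le q_2$ at $t=0$, then $q_1\le q_2$.*

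*Proof.* The function $g=1/q_2-1/q_1$ has the sign of $q_1-q_2$, and $g_t+\eta g_x\le(q_1-q_2)_{\eta\eta}$. Kato's inequality, tested with $(1-s-\eta)_+$, gives

$$\frac d{dt}\iint g_+\,(1-s-\eta)_+\,dx\,d\eta\le\int(q_1-q_2)_+\big|_{\eta=1-s}\,dx .$$

Integrate in time and let $s\to0$. ∎

We apply the lemma in four steps. In each, $h>0$ is small and then tends to zero.

1. By (G2), $q_0(x-ct,\eta)$ is a supersolution. So $q(h,x+ch,\eta)\le q_0(x,\eta)$. Comparing two solutions gives $q(t+h,x+ch,\eta)\le q(t,x,\eta)$. Hence $f_0,f_1\le0$, and $k\le0$ by (5.5).

2. Since $k\le0$, the function $e^sq$ is a supersolution for constant $s\ge0$ and a subsolution for $s\le0$. Thus the inequality $q(t,x\pm h,\eta)\le e^{Mh}q(t,x,\eta)$ propagates from $t=0$. Hence $|p|\le M$.

3. The function $e^{-2Mt}q_0$ is a subsolution, so $q(h)\ge e^{-2Mh}q_0$. By step 2, $q(t+h)\ge e^{-2Mh}q(t)$. Hence $f_0\ge-2M$ and $k\ge-3M$.

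4. By (G2), $e^{-\delta t/2}q_0(x-ct,\eta)$ is a supersolution for small $t$. So $q(h,x+ch,\eta)\le e^{-\delta h/2}q_0(x,\eta)$. Let $s(t)=\frac{\delta h}2e^{-6Mt}$. Then $e^{-s(t)}q$ is a supersolution, because $-s'=6Ms\ge|k|(1-e^{-2s})$. Comparing it with $q(t+h,x+ch,\eta)$ gives $f_c\le-\frac\delta2e^{-6Mt}$.

Therefore, on $(0,T_*)$,

$$-3M\le k\le-c_1,\qquad|p|\le M .$$

Since $a|_{Y=0}=0$, we get $-3MY\le a\le-c_1Y$. In particular $U_{YY}\le0$. Also $\omega\le\sup q_0$ by step 1, and

$$\omega(Y)\le\omega(Y')e^{-c_1(Y^2-Y'^2)/2}\quad(Y'\le Y),\qquad|U_x|+|\omega_x|+|\omega_Y|\le C\langle Y\rangle^2\omega,\qquad|v|\le C.\tag{5.6}$$

Here we used $U_x=\omega\int_0^Yp$ and $\omega_x=p\omega+aU_x$.

### 5.3 Analyticity in $x$ is preserved

For $j\ge1$, let $(u_j,v_j,\omega_j)=\partial_x^j(U,v,\omega)/j!$ and

$$g_j=\omega_j-au_j=\omega\,\partial_Y(u_j/\omega),\qquad G_j=\|\varpi g_j\|_2,\qquad D_j=\|\varpi\partial_Yg_j\|_2 .$$

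The norms are now taken in $(x,Y)$. They are finite for $t<T_*$ by (5.1).

By (5.6),

$$\varpi|u_j|(Y)\le\int_0^Ye^{-c_1(Y^2-Y'^2)/4}(\varpi|g_j|)(Y')\,dY' .$$

Schur's test gives $\|\langle Y\rangle^{n+1}\varpi u_j\|_2\le C\|\langle Y\rangle^n\varpi g_j\|_2$ for $n=0,1$. Together with $|a|\le CY$, $|k|\le C$ and (5.1), this yields

$$\begin{gathered}\|\varpi\omega_j\|_2+\|u_j\|_{L^2_xL^\infty_Y}\le CG_j\le CD_j,\qquad\|v_j\|_{L^2_xL_Y^\infty}\le CjG_{j+1},\\ \|\varpi\partial_Y\omega_j\|_2+\|Y\varpi\omega_j\|_2\le CD_j .\end{gathered}\tag{5.7}$$

The functions $u_j,v_j,\omega_j$ have zero mean in $x$. So (5.7) also holds with $L^\infty_x$ in place of $L^2_x$, if the indices on the right are raised by one and a factor $Cj$ is added.

Let $\mathcal P=\partial_t+U\partial_x+v\partial_Y-\partial_Y^2$. Differentiating (1.2) gives

$$\mathcal Pu_j+u_jU_x+v_j\omega=-\sum(u_l\partial_xu_i+v_l\omega_i),$$

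where sums are over $l,i\ge1$ with $l+i=j$. From $\mathcal P\omega=0$ we get $\mathcal Pa=2ak-\omega_x+aU_x$. Applying $\partial_Y-a$ therefore gives

$$\mathcal Pg_j-2kg_j=-S_j,\qquad \partial_Yg_j|_{Y=0}=0,$$

$$S_j=\sum\big[(i+1)u_lg_{i+1}+v_l(\partial_Y-a)\omega_i\big].$$

By (5.1), (5.2) and $|v|\le C$,

$$\frac12\frac d{dt}G_j^2+\frac14D_j^2\le CG_j^2+\Big|\iint\varpi^2S_jg_j\Big| .\tag{5.8}$$

*The case $j=2$.* Here $S_2=2U_xg_2+v_1(\partial_Y-a)\omega_x$. Integrate the last term by parts in $Y$, using $\partial_Yv_1=-2u_2$ and the pointwise bound on $\omega_x$ in (5.6). The integral in (5.8) is then at most $CG_2D_2$. Hence $G_2$ is bounded on $[0,T_*)$, and $D_2\in L^2(0,T_*)$.

*The case $j\ge3$.* Taking $u_l$ in $L^\infty$ gives

$$\|\varpi(i+1)u_lg_{i+1}\|_2\le C\,l\,i\,G_{l+1}G_{i+1}.$$

In the second term of $S_j$, put the factor with the smaller index in $L^\infty_x$. This gives the bound $Cl^2G_{l+2}D_i$ if $l\le i$, and $C\,l\,i\,G_{l+1}D_{i+1}$ if $l>i$. Altogether,

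$$\|\varpi S_j\|_2\le C\sum_{\substack{m+n=j+2\\ m,n\ge2}}m\min(m,n)\,G_mD_n .\tag{5.9}$$

All indices on the right are at most $j$.

Fix $J$ and a decreasing positive function $r(t)$. Put $X_j=j^3r^{j-2}G_j$ and $E_j=j^3r^{j-2}D_j$, and

$$\mathsf y=\sum_{j=3}^JX_j^2,\qquad\mathsf z=\sum_{j=3}^JjX_j^2,\qquad\mathsf d=\sum_{j=3}^JE_j^2 .$$

Multiply (5.8) by $j^6r^{2j-4}$. A term of (5.9) then contributes

$$X_jX_mE_n\,\frac{j^3\min(m,n)}{m^2n^3}.$$

If $n\le m$, then $m\ge3$ and the fraction is at most $C\sqrt{jm}/n^2$. If $m<n$, then $n\ge3$ and the fraction is at most $C/m$. Summing over $j$ and using Cauchy–Schwarz,

$$\frac12\mathsf y'+\frac14\mathsf d\le C\mathsf y+\frac{r'}{3r}\,\mathsf z+C_2\,\mathsf z\,(D_2+\sqrt{\mathsf d})+C\sqrt{\mathsf y(1+\mathsf y)\,\mathsf d}.$$

Define $r$ by the ordinary differential equation

$$r'=-3C_2\,r\,(D_2+\sqrt{\mathsf d}).$$

Its right side is Lipschitz in $r\in[0,1]$, with a constant that is locally integrable in time. With this choice,

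$$\mathsf y'+\tfrac14\mathsf d\le C\mathsf y(1+\mathsf y).$$

By (G1), $\mathsf y(0)\le Cr(0)^2$ for small $r(0)$. So we can fix $r(0)$, independently of $J$, such that $\mathsf y\le1$ and $\int\mathsf d\,dt\le C$ on $[0,T_*)$. The equation for $r$ then gives $r\ge r_*>0$, again independently of $J$.

Let $J\to\infty$. Use (5.7) for the nonzero Fourier modes and (5.6) for the zero mode. We obtain

$$\int_0^{T_*}\|\omega(t)\|_{r_*/2}^2\,dt<\infty .$$

If $T_*<T+1$, Lemma 5.1 would force $1+\|\omega(t)\|^2_{r_*/2}\ge c/(T_*-t)$, which is not integrable. Hence $T_*=T+1$. As $T$ is arbitrary, the solution is global. Also $\sup_{t\le T}\|\omega(t)\|_{2\rho_2}<\infty$ for some small $\rho_2>0$.

### 5.4 Analyticity in a sector

For real $\theta$, the function $\omega^\theta=e^\theta\omega(t,x,e^\theta Y)$ solves (5.3) with $\zeta=e^{-2\theta}$. Replace $\tau$ by $2\tau+T$, which at least halves $\mu$ on $[0,T]$. Then $\|\omega^\theta(t)\|_{2\rho_2}\le A$ for some $A\ge1$, all $t\le T$ and all small real $\theta$.

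We claim that $\theta\mapsto\omega^\theta(t)$ extends holomorphically to a disc around $0$, and is bounded there in $\|\cdot\|_{\rho_2}$ uniformly for $t\le T$.

At $t=0$ this follows from (G1). Suppose it holds at $t_0$, and shrink the disc so that $\|\omega^\theta(t_0)\|_{\rho_2}\le2A$. Lemma 5.1 gives a holomorphic solution for a time $c/(4A^2)$, bounded in $\|\cdot\|_{\rho_2/4}$. For real $\theta$ it equals $\omega^\theta$, by uniqueness.

Each $\|\varpi\partial_Y\hat\omega^\theta_n(t)\|_2$ is thus at most $C$ on the disc and at most $Ae^{-2\rho_2|n|}$ on its real diameter. By the two-constants theorem, it is at most $Ce^{-3\rho_2|n|/2}$ on a smaller disc. This restores the bound in $\|\cdot\|_{\rho_2}$. The time step is fixed, so finitely many steps prove the claim.

Consequently $\omega$ extends holomorphically to a domain $\{|\operatorname{Im}x|<\rho',\ |\arg Y|<\rho'\}$, with Gaussian decay. So does $U-1$. For $|Y|\ge1$, Cauchy's estimate gives the same decay for $\omega_Y$ in a smaller sector.

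To bound $\omega_Y$ near $Y=0$, apply Duhamel's formula to (5.3) for $\omega^\theta$ at fixed complex $x$. The function $\partial_Y\omega_0^\theta$ is bounded, and the source is bounded in $L^\infty_tL^2_Y$. The $Y$-derivative of the heat kernel has $L^2$ norm $O(t^{-3/4})$, which is integrable. So $\partial_Y\omega^\theta$ is bounded. Finally, (1.2) shows that $U$ is Lipschitz in $t$.

Thus $(e_1,U)$ is an analytic pair on $[0,T]$. Since $U_{YY}\le0$, Rayleigh's theorem gives $\gamma\equiv0$, and Theorem 2 applies on $[0,T]$. ∎
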